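\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\B{\mathfrak{B}}
\def\Sc{\mathcal{S}}
\def\hh{\hat h}
\def\eps{\varepsilon}
\def\ev{\mathrm{ev}}
\def\ar{\mathrm{ar}}
\def\Crit{\mathrm{Crit}}
\DeclareMathOperator{\size}{size}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title{Lehmer's problem for geometric canonical height functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a rational map over a complex function field, neither isotrivial nor flexible Latt\`es. We show that a point of degree $D$ is preperiodic or has canonical height at least $cD^{-1-\eps}$. This is the dynamical Lehmer conjecture for $f$, up to $\eps$. We also show that $f$ has $O(D^{1+\eps})$ preperiodic points of degree at most $D$. In both statements the exponent $1$ is optimal. It follows that the $n$-th dynatomic polynomial of $f$ has subexponentially many irreducible factors.
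\end{abstract}

\maketitle

\section{Introduction}
Let $K=\C(\B)$, where $\B$ is a polarized smooth complex projective variety, and let $f:\P^1_K\to\P^1_K$ have degree $d\ge2$. Denote by $\hh:\P^1(\overline K)\to\mathbb R_+$ its canonical height. For a point $x$ we write $\deg x=[K(x):K]$ and $x_l=f^l(x)$. The map $f$ is {\em isotrivial} if it is conjugate over $\overline K$ to a map defined over $\C$.

Over each finite extension of $K$, the positive values of $\hh$ stay away from zero \cite{Baker09,Zhang}. The dynamical Lehmer conjecture (see \cite[Conjecture 3.25]{Silverman} for number fields) predicts the size of this gap: $\hh(x)\ge c/\deg x$ unless $x$ is preperiodic. Our main result gives the predicted exponent, and also counts the points below the gap.

\begin{thm}\label{theorem}
Assume that $f$ is neither isotrivial nor a flexible Latt\`es map. For every $\eps>0$ there are $c,C>0$ with the following properties.
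\begin{enumerate}
\item Every non-preperiodic $x\in\P^1(\overline K)$ satisfies $\hh(x)\ge c\,(\deg x)^{-1-\eps}$.
\item For every $D\geq1$, at most $CD^{1+\eps}$ preperiodic points of $\P^1(\overline K)$ have degree at most $D$.
\end{enumerate}
\end{thm}

\begin{rem}\normalfont
Iterated preimages and periodic points show that the exponent $1$ cannot be lowered in (1) or (2). We do not remove the $\eps$, so the exact form of the conjecture is not proved here. For isotrivial maps the bound $c/\deg x$ on positive heights is obvious. For flexible Latt\`es maps, (1) is a question on elliptic curves which we do not treat, and (2) is false: torsion points give about $D^{3/2}$.
\end{rem}

\begin{cor}\label{corollary}
Under the same assumptions, the solutions of $f^n(x)=x$ form $O(d^{\eps n})$ Galois orbits. If $a$ is not preperiodic, every point of $f^{-n}(a)$ has degree at least $c_a d^{(1-\eps)n}$, with $c_a>0$ independent of $n$.
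\end{cor}

Let us place these statements among earlier results. The existence of the gap is due to R.~Benedetto \cite{Benedetto} for polynomials, to M.~Baker \cite{Baker09} for rational maps (see also L.~DeMarco \cite{DeMarco}), and to Y.~Zhang \cite{Zhang} in every dimension, after work of T.~Gauthier and G.~Vigny \cite{GV}. Counting small points in a given field, as in \cite{Baker06}, leads to a gap of size $\exp(-CD\log D)$ in degree $D$. Over number fields, polynomial bounds are known for special polynomials, by P.~Habegger and H.~Schmidt \cite{HS} and J.~Mello \cite{Mello}. The dynatomic polynomials of $z^2+t$ are irreducible by T.~Bousch \cite{Bousch}. The work closest to ours is that of Z.~Ji and J.~Xie \cite{JX}. They prove that the ratio of genus to degree tends to infinity along curves of small {\em arithmetic} height. The idea that bifurcations force small curves to ramify is theirs.

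Our proof measures this ramification. A small point of degree $D$ defines a cover of $\B$ with at most about $\chi D\log_dD$ ramification points, where $\chi$ is the critical height (Section \ref{s:height}). A point violating (1) also has small arithmetic height (Section \ref{s:ar}). If its first $n$ iterates satisfy no unexpected relation, we can then find about $\chi Dn$ ramification points by a length--area argument (Sections \ref{s:bif} and \ref{s:rel}). A descent deals with the relations (Section \ref{s:proof}).

\section{Canonical height function}\label{s:height}
Let $\Crit$ be the critical set of $f$ and put
$$\chi=\sum_{c\in\Crit}(\deg_cf-1)\,\hh(c).$$
A non-isotrivial map with $\chi=0$ is postcritically finite by \cite{Baker09}, hence flexible Latt\`es by \cite{McMullen}. So $\chi>0$, and we use the hypothesis only in this form.

We may replace $K$ by a finite extension. We may also replace $\B$ by a generic complete intersection curve, whose algebraically closed field of constants is isomorphic to $\C$. Both operations multiply heights by a constant and do not increase degrees. From now on $\B$ is a curve, and $|a|_v=e^{-\mathrm{ord}_v a}$. The Weil height $h$ satisfies $h=\hh+O(1)$.

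We recall some facts from \cite[Chapter 10]{BR}. Fix a homogeneous lift $F$ of $f$. At a place $v$, let $G_v=\lim d^{-n}\log\|F^n\|_v$, let $\mu_v$ be the equilibrium measure, and let $[x,y]$ be the chordal distance. For lifts $X,Y$ of $x,y$ set
$$g_v(x,y)=-\log|X\wedge Y|_v+G_v(X)+G_v(Y)-\tfrac1{d(d-1)}\log|\mathrm{Res}\,F|_v.$$
Then $\int g_v(x,\cdot)\,d\mu_v=0$ and $g_v=-\log[\cdot,\cdot]+O(1)$, with no error term where $F$ has good reduction. For $x\neq y$ and a nonzero binary form $Q$, the product formula gives
\begin{equation}\label{mahler}
\begin{gathered}
\sum_vg_v(x,y)=\hh(x)+\hh(y),\\
\sum_v\int\big(\log|Q|_v-(\deg Q)G_v\big)d\mu_v=\sum_{Q(x)=0}\hh(x).
\end{gathered}
\end{equation}
Finite Galois-stable sets whose sizes tend to infinity and whose heights tend to zero equidistribute to $\mu_v$.

For $N=d^k$, let $\ev_k(x)\in\P^{N-1}$ be the tensor product of the Veronese vectors of degree $d-1$ of $x_0,\dots,x_{k-1}$. Since $f_*\mathcal O(d-1)$ is a trivial bundle, the coordinates of $\ev_k$ are a basis of the binary forms of degree $N-1$. Moreover
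\begin{equation}\label{evheight}
h(\ev_k(x))\le N\hh(x)+O(k).
\end{equation}

\begin{lem}\label{place}
\begin{enumerate}
\item For each $D$ there is $c_D>0$ such that only finitely many points satisfy $\deg x\le D$ and $\hh(x)<c_D$.
\item There is a place $v$ with the following property. For all $\eta,\kappa>0$ there are a finite set $\mathcal A\subset\overline K$ and $c>0$ such that, if $0<\hh(x)<c$, a proportion at least $1-\eta$ of the conjugates of $x$ lie within chordal distance $e^{-\kappa}$ of $\mathcal A$ at $v$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{mahler} applied to the Jacobian of $F$, the Lyapunov exponents $\int\log\|f'\|_v\,d\mu_v$ add up to $\chi$. Choose $v$ where the exponent is positive. For a Berkovich point $\xi$ one has $\|(f^k)'\|(\xi)\,\mathrm{diam}\,\xi\le\mathrm{diam}\,f^k(\xi)\le1$. By Birkhoff's theorem $\mu_v$ is therefore carried by classical points (compare \cite{FRL25}). In particular it has no atom.

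Suppose (1) fails. The orbit measures of a sequence of distinct points of degree at most $D$, with heights tending to zero, then accumulate at a finitely supported measure. Unions of more and more of these orbits contradict equidistribution. For (2), cover a set of $\mu_v$-measure greater than $1-\eta$ by finitely many open discs of radius $e^{-\kappa}$ centred in $\overline K$. Then apply equidistribution, which is allowed by (1).
\end{proof}

Let $R(x)$ be the degree of the ramification divisor of the cover of $\B$ with function field $K(x)$.

\begin{prop}\label{upper}
Let $\eps>0$. If $D=\deg x$ and $\hh(x)\le1/D$, then
$$R(x)\le(1+\eps)\chi D\log_dD+O_\eps(D).$$
\end{prop}
\begin{proof}
Write $E_v(S)=\sum g_v(y,y')$, summed over ordered pairs of distinct points of $S$. Fix a large integer $r_0$. For $D\ge r_0$ choose $k\geq0$ and $r_0\le r<dr_0$ with $N:=rd^k\le D<(r+1)d^k$. Fix distinct constants $a_1,a_2,\dots\in\C$ whose residue classes at the bad places contain no postcritical point. Let $W=f^{-k}\{a_1,\dots,a_r\}$, a set of $N$ points.

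At a good place, $E_v(W)=-\sum_{w}\log\|(f^k)'(w)\|$ and $\|f'(y)\|=\prod_c[y,c]^{\deg_cf-1}$. Hence
\begin{equation}\label{good}
\sum_{v\ \mathrm{good}}E_v(W)\le r\sum_{j<k}\sum_c(\deg_cf-1)\,d^j\,h(c_{k-j})\le N\big(k\chi+O(1)\big).
\end{equation}

Let $v$ be bad. We claim that $E_v(S)\ge E_v(W)-O(N)$ for every set $S$ of $N$ points. Put
$$u_w(y)=\sum_{w'\in W\setminus\{w\}}g_v(y,w')=\sum_{i\le r}g_v(y_k,a_i)-g_v(y,w).$$
Cauchy's determinant identity and the ultrametric inequality give
$$\tfrac12E_v(S)+\tfrac12E_v(W)\ge\sum_w\inf u_w,\qquad\text{while}\qquad E_v(W)=\sum_wu_w(w).$$
Also $u_w(y)\ge-\log([y_k,w_k]/[y,w])-O(1)$ and $u_w(w)=-\log\|(f^k)'(w)\|+O(1)$.

In residue characteristic zero, the preimage under $f^k$ of the residue classes of the $a_i$ consists of $N$ disjoint open discs, each mapped isomorphically. If the disc of $w$ does not contain the Gauss point, it is a chordal ball, so $[y_k,w_k]\le\|(f^k)'(w)\|[y,w]$ for all $y$. Then $\inf u_w\ge u_w(w)-O(1)$. At most one $w$ remains. Since $f$ is Lipschitz and $[w_k,c_{k-j}]=1$, we have $[w_j,c]\ge e^{-O(k)}$ for $j<k$ and $c\in\Crit$. So the loss for this $w$ is $O(k^2)$. The claim follows.

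Average the claim over the $N$-element subsets of the Galois orbit $\mathcal O$ of $x$. Using $\sum_vE_v(W)\ge0$ and \eqref{good}, we get
$$\sum_{v\ \mathrm{bad}}E_v(\mathcal O)\ge-\frac{D(D-1)}{N-1}\big(k\chi+O(1)\big).$$
On the other hand $\sum_vE_v(\mathcal O)\le2D$. The ramification above $v$ is at most the order of the discriminant $E_v(\mathcal O)$ if $v$ is good, and at most $D$ if $v$ is bad. We conclude by taking $r_0$ large.
\end{proof}

\section{Arithmetic height of small points}\label{s:ar}
Let $k_0\subset\C$ be a finitely generated field of definition of $\B$ and $F$, and let $K_0=k_0(\B)$. Choose a nonconstant $t\in K_0$ and a transcendence basis $t_1,\dots,t_r$ of $k_0$. We use the following product formula on $\overline{K_0}$, see \cite{Moriwaki,CM}. The archimedean places are the complex embeddings, with the probability measure lifting the product of Fubini--Study measures in $(t,t_1,\dots,t_r)$. The other places lie above the irreducible elements $\pi$ of $\mathbb Z[t,t_1,\dots,t_r]$, each weighted by the archimedean mean of $\log|\pi|$, which is non-negative. Let $h^\ar$ and $\hh^\ar=h^\ar+O(1)$ be the resulting Weil and canonical heights. Formulas \eqref{mahler} and \eqref{evheight} hold for them, with an integral over the places.

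\begin{prop}\label{arith}
Let $0<\eps<1$ and let $n$ be large. If $\hh(x)\le d^{-n}$ and $\deg x\le d^{(1-\eps)n}$, then $x$ is algebraic over $K_0$ and $\hh^\ar(x)=O(n\,d^{-(1-\eps)n})$.
\end{prop}

The proof is modelled on the fact that an algebraic number of small Mahler measure is a root of a polynomial with coefficients $0,\pm1$ \cite{Pathiaux}.

\begin{proof}
Points of height zero are preperiodic by Lemma \ref{place}, so assume $\hh(x)>0$. We first show that, for a suitable integer $A=A(\eps)$ and large $n$,
\begin{equation}\label{ternary}
\hh(x)\le d^{-n-A},\quad\deg x\le d^{(1-\eps)n}\quad\Longrightarrow\quad(\deg x)\,\hh^\ar(x)=O(n).
\end{equation}
By \eqref{evheight}, $h(\ev_n(x))\le C_0n$ with $C_0$ depending only on $f$. Choose $\eta>0$ so small that $d^{2\eta n}\binom{n+\lceil\eta n\rceil}{n}\le d^{\eps n/3}$ for large $n$, and then $\kappa>2C_0/\eta$. Take $v,\mathcal A,c$ from Lemma \ref{place}, and $A$ with $d^{-A}<c$. For at least half of the conjugates $y$ of $x$, all but $2\eta n$ of the indices $l<n$ are {\em good}, meaning that $[y_l,\alpha_l]\le e^{-\kappa}$ for some $\alpha_l\in\mathcal A$.

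A linear form $\Phi$ in the coordinates of $\ev_n$ is a multihomogeneous polynomial of degree $d-1$ in $n$ pairs of variables $(X_l,Y_l)$. Given $y$ as above, expand $\Phi$ using, for good $l$, the variables $(X_l-\alpha_lY_l,Y_l)$ if $|\alpha_l|_v\le1$ and $(Y_l-\alpha_l^{-1}X_l,X_l)$ otherwise. We require every monomial to have total degree at least $\eta n$ in the variables vanishing at the $\alpha_l$. This is at most $d^{\eps n/3}$ linear conditions for each $y$.

Treat the numbers $\alpha^{\pm1}$ that occur as indeterminates. Each condition then splits into $n^{O(1)}$ linear equations with integer coefficients of size $e^{O(n)}$. In total we have at most $d^{(1-\eps/2)n}$ equations in $d^n$ unknowns. By the box principle there is a solution $\Phi\neq0$ with coefficients in $\{0,\pm1\}$.

At $v$, the normalized value of $\Phi$ at $\ev_n(y)$ is at most $e^{-\kappa\eta n}$ for half of the conjugates $y$. Since $\kappa\eta n/2>h(\ev_n(x))$, the product formula over $K$ forces $\Phi(\ev_n(x))=0$. Thus $x$ is a root of the nonzero form $Q(X)=\Phi(X,F(X),\dots,F^{n-1}(X))$ over $K_0$. At each place $w$ of $K_0$ we have $\log|Q|_w-(\deg Q)G_w\le nC_w$, where $C_w$ is integrable and depends only on $F$. So \eqref{ternary} follows from \eqref{mahler}.

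Now let $x$ be as in the statement. The sequence $d^l\deg x_l$ is non-decreasing and grows by a factor at most $d$ at each step. Take the largest $l$ with $d^l\deg x_l\le d^{(1-\eps)n}$. Then $n-l\ge\eps n$, and \eqref{ternary} applies to $x_l$ with $\eps/2$ and $n-l-A(\eps/2)$ in place of $\eps$ and $n$. Hence $\hh^\ar(x)=O(n/(d^l\deg x_l))$, as required.
\end{proof}

\section{Preliminaries on bifurcation measures}\label{s:bif}
We first take care of critical relations. Choose $q_0$ such that $q\le q_0$ whenever $f^q(c)=c'$ for non-preperiodic critical points $c,c'$. Let $\Sc$ be the preimage under $f^{q_0}$ of the set of non-preperiodic critical points whose orbit contains no further critical point. For $z\in\Sc$ put $e_z=\deg_zf^{q_0+1}\ge2$. Then $z_q\notin\Sc$ for $q\ge1$, and $z_q\notin\Crit$ for $q>q_0$. For each non-preperiodic $c\in\Crit$ there is exactly one $l\le q_0$ such that $f^{-l}(c)$ meets $\Sc$, and then $f^{-l}(c)\subset\Sc$. The chain rule therefore gives
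\begin{equation}\label{chi}
\sum_{z\in\Sc}(e_z-1)\hh(z)=\chi.
\end{equation}
After a finite extension and a constant change of coordinate, $\Sc\cup\Crit\subset K$.

Let $\Sigma\subset\B$ be a finite set containing the bad places, the zeros and poles of $dt$, the poles of the elements of $\Sc\cup\Crit$, and the parameters at which some $e_z$ jumps. We use $t$ both as a point and as a local coordinate of $\B\setminus\Sigma$. Normalize $dd^c\log|s|=\delta_0$. Tangent vectors to $\P^1$ are measured with the spherical metric, whose area form of mass one is $\omega$.

On $(\B\setminus\Sigma)\times\P^1$ we have the Green current $\hat T=\omega+dd^c\gamma$, where $\gamma=G_t-\log\|\cdot\|$. Its slices are the equilibrium measures $\mu_t$. The function $\gamma$ has at most logarithmic growth near $\Sigma$. Over a compact set it is H\"older continuous, so discs of radius $r$ have $\mu_t$-measure $O(r^\alpha)$. Here and below $\alpha>0$ is a small constant. The mass of $\hat T$ on the curve defined by a point $x$ is $(\deg x)\hh(x)$ \cite{GV}. In particular, for $a\in K$ the measure $\mu_a=a^*\hat T$ has mass $\hh(a)$. It has no atom.

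We will use a standard consequence of integration by parts. If $dd^c\phi\ge-\Theta$ on a compact curve, with $\Theta$ a positive measure, then
\begin{equation}\label{energy}
\int_{\{a<\phi<b\}}d\phi\wedge d^c\phi\le(b-a)\|\Theta\|.
\end{equation}

The next lemma is a uniform version of the growth of parameter derivatives found by H.~De Th\'elin, T.~Gauthier and G.~Vigny \cite{DGV}. For related recurrence and transversality estimates, see \cite{DAO,Reg}.

\begin{lem}\label{typical}
Let $U\subset\B\setminus\Sigma$ be compact, $z\in\Sc$, $b\in\Sc\cup\Crit$, and $a=z+s$ with $s\in\C$, $|s|\le1$. Uniformly in $s$, $q\geq0$ and $0<\eta<1$,
\begin{enumerate}
\item $\mu_a\{t\in U:|a_q-b|\le\eta\}=O(\eta^\alpha+d^{-q})$;
\item $\mu_a\{t\in U:\|\partial_ta_q\|\le d^{q/4}\}=O(d^{-\alpha q})$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\mu_a=d^{-q}a_q^*\hat T$. This settles the cases where $a_q=b$ or $a_q$ is constant. Otherwise let $\phi=\log(|a_q-b|/\eta)$ in case (1), and $\phi=\log(d^{-q/4}\|\partial_ta_q\|)$ in case (2). As $a_q$ has degree $O(d^q)$ on $\B$, the total variation of $dd^c\phi$ is $O(d^q)$. Let $w$ be the product of a fixed cut-off for $U$ and a fixed smooth function of $\phi$, equal to $1$ for $\phi\le0$ and to $0$ for $\phi\ge1$. By \eqref{energy}, $\|dd^cw\|=O(d^q)$. For either choice of $\gamma'$ below,
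$$\int w\,d\mu_a=d^{-q}\int w\,a_q^*(\omega+dd^c\gamma')+O\Big(\sup_{\mathrm{supp}\,w}|\gamma-\gamma'|(t,a_q(t))\Big).$$
In case (1) take $\gamma'(t,x)=\gamma(t,b(t))$. The error term is $O(\eta^\alpha)$. The integral on the right is $O(\eta^2d^q+1)$, because $a_q-b$ has degree $O(d^q)$ and is $O(\eta)$ on the support of $w$. In case (2) let $\gamma'$ be a smoothing of $\gamma$ at scale $d^{-q/8}$. The error term is exponentially small in $q$, and the integral is $O(d^{q/4}d^{q/2})$.
\end{proof}

\section{Relations between the iterates of a small point}\label{s:rel}
For an irreducible curve $Z\subset(\P^1)^2$ over $\overline K$, let $\size Z$ be the larger of the two degrees of the union of its Galois conjugates.

\begin{prop}\label{relation}
Let $0<\eps<1$ and let $n$ be large. Let $Y\subset\P^1(\overline K)$ be finite, non-empty and Galois-stable, with
$$\deg y\le d^{(1-\eps)n}\quad\text{and}\quad\hh(y)\le d^{-(1+\eps)n}\qquad(y\in Y).$$
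Then there are $0\le i<j\le n$ and an irreducible curve $Z$, other than the graph of $f^{j-i}$, such that $\size Z\le e^{n^{2/3}}$ and $(y_i,y_j)\in Z$ for at least $e^{-n^{2/3}}|Y|$ points $y\in Y$. In particular $|Y|\le2e^{2n^{2/3}}d^n$.
\end{prop}

\begin{proof}
The last assertion follows by intersecting $Z$ with the graph.

Put $\theta=e^{-\sqrt n}$. It is enough to find a possibly reducible curve with both degrees at most $1/\theta$, not containing the graph, which carries a proportion $\theta$ of $Y$. Indeed, one of its components carries a proportion $\theta^2/2$, and so does each conjugate of that component. If there are fewer than $4/\theta^2$ conjugates, we are done. Otherwise two of them share a proportion $\theta^{O(1)}$, by inclusion--exclusion. By B\'ezout's theorem a single point then carries a proportion $\theta^{O(1)}$, and the vertical line through it will do.

Suppose that, for infinitely many $n$, there is a set $Y$ with no such curve. Let $D=|Y|$. Let $\Gamma\to\B$ be the smooth, possibly disconnected, cover of degree $D$ defined by $Y$, and view $y_l$ as a map $\Gamma\to\P^1$. By Proposition \ref{arith}, applied with $\lfloor(1+\eps)n\rfloor$ and $\eps/8$, both $h(y_l)$ and $h^\ar(y_l)$ are $O(1)$ for $l\le(1+\eps/2)n$. Put $L=\lfloor n^{1/20}\rfloor$. All constants below are independent of $n$, and $c>0$ denotes a small one.

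\medskip\noindent{\em Step 1. Equidistribution and independence.}
We consider two kinds of vectors indexed by $y\in Y$:
\begin{itemize}
\item $\ev_k(y_i)$ for a given $i<n$, where $N=d^k$ is the largest power of $d$ not exceeding $e^{L^{10}}$;
\item $\ev_k(y_i)\otimes\ev_k(y_j)$ for given $i+L^8<j<n$, where $N=d^k$ is the largest power not exceeding $e^{L^7}$.
\end{itemize}
They lie in a space of dimension $N'=N$ or $N'=N^2$. By our assumption, a hyperplane contains a proportion less than $\theta$ of them. (In the second case the graph has too large a degree to lie in the corresponding curve.) Pick a basis at random, each vector being chosen uniformly among those outside the span of the previous ones. Each of the chosen points has a law within $\theta$ of the uniform law on $Y$.

At a place of $\overline{K_0}$, let $V\le1$ be the absolute value of the determinant of this basis divided by the product of the norms of its vectors. We use Euclidean norms at archimedean places. By the product formula, the integral of $\log(1/V)$ over all places is the sum of the heights of the vectors, which is $O(N'k)$. By the Borel--Cantelli lemma, for almost every embedding $\sigma:\overline{k_0}\to\C$ and all large $n$ in our sequence,
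\begin{equation}\label{volume}
\int_{\B_\sigma}\mathbb E\log(1/V)\;t^*\omega\le n^5N'
\end{equation}
for all choices of indices. Fix such a $\sigma$, extend it to an automorphism of $\C$, and transport all the data by it. Geometric heights and degrees are unchanged, so we drop $\sigma$ from the notation.

Now choose a compact $U\subset\B\setminus\Sigma$ with $\mu_z(U)\ge(1-\eps/5)\hh(z)$ for all $z\in\Sc$, and a compact neighbourhood $U'\subset\B\setminus\Sigma$ of $U$. Let $\nu_{i,t}$ and $\nu_{ij,t}$ be the distributions of $y_i$ and $(y_i,y_j)$ on the fibre of $\Gamma$ over $t$. We claim that, for $i<n$ and every $(1,1)$-form $\Omega$ supported over $U'$,
\begin{equation}\label{E1}
\Big|\frac1D\int_\Gamma(t,y_i)^*\Omega-\int\hat T\wedge\Omega\Big|\le e^{-L^9}\|\Omega\|_{C^2}.
\end{equation}
We also claim that, for $j-i>L^8$, almost every $t\in U'$, and all discs $\Delta,\Delta'$ in a fixed bounded part of $\C$,
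\begin{equation}\label{E2}
\nu_{ij,t}(\Delta\times\Delta')\le n\,\mu_t(2\Delta)\mu_t(2\Delta')+\epsilon_{ij}(t),\qquad\int_{U'}\epsilon_{ij}\,|dt|^2\le e^{-cL^7}.
\end{equation}

For vectors of the first kind the determinant is a multiple of a Vandermonde determinant. If $\xi_1,\dots,\xi_N$ are the chosen points in the fibre over $t\in U'$, then
$$\log V=c_t-\tfrac12\sum_{a\ne b}g_t(\xi_a,\xi_b)+O(N\log N),$$
where $c_t$ does not depend on the points. Averaging over $\mu_t^{\otimes N}$ and using $V\le1$ gives $c_t\le O(N\log N)$. The energy inequality of C.~Favre and J.~Rivera-Letelier \cite[\S2]{FRL06} bounds the squared Wasserstein distance $W_1^2$ between the empirical measure of the $\xi_a$ and $\mu_t$ by $CN^{-2}\sum_{a\neq b} g_t(\xi_a,\xi_b)+O(\log N/N)$. Its constants depend only on the H\"older data of $\gamma$. With \eqref{volume} we get $\int_{U'}W_1(\nu_{i,t},\mu_t)|dt|^2\le N^{-1/3}$.

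The map $x\mapsto g_t(\cdot,x)\in L^1$ is H\"older. Hence $u(t,x)=-\int g_t(x,\cdot)d\nu_{i,t}$ has norm at most $N^{-c}$ in $L^1(U'\times\P^1)$. Finally, $dd^cu$ equals $\frac1D(t,y_i)_*[\Gamma]-\hat T$ minus the pull-back of a measure on the base. The mass of that measure is the mean of $\hh(y_i)$, which is at most $d^{-\eps n}$. This proves \eqref{E1}.

For \eqref{E2}, let $Q$ be a linear form of norm one in $\ev_k$, viewed as a binary form. Then $\log|Q|-(N-1)G_t$ is at most $O(\log N)$, and its Laplacian is $[Q=0]-(N-1)\mu_t$. Suppose $Q$ vanishes at the centre of $\Delta$ to order
$$k_\Delta=\big\lceil CN\big(\mu_t(2\Delta)\log N+N^{-\alpha/2}\big)\big\rceil,$$
with $C$ large. The Poisson--Jensen formula on $2\Delta$ gives $|Q|\le e^{-\sqrt N}\|\ev_k\|$ on $\Delta$. So the normalized vectors of the points of $\Delta\times\Delta'$ lie within $2e^{-\sqrt N}$ of a subspace of dimension at most $k_\Delta k_{\Delta'}$. If $M$ of the $N^2$ chosen points lie in $\Delta\times\Delta'$, it follows that
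$$\log(1/V)\ge(M-k_\Delta k_{\Delta'})\sqrt N-O(N^2\log N).$$
Since $\mathbb EM\ge N^2(\nu_{ij,t}(\Delta\times\Delta')-\theta)$, we obtain \eqref{E2} from \eqref{volume}.

\medskip\noindent{\em Step 2. The slope of $\Gamma$ near $\Sc$.}
For $z\in\Sc$ set
$$\delta=e^{-L^3},\qquad T=L^4,\qquad\delta_z=\delta e^{-T/(e_z-1)},\qquad p=L^5,\qquad\rho=e^{-L^6}.$$
Let $E_z$ be the set of $t\in U$ such that $|z_q(t)-b(t)|\ge e^{-L}$ whenever $0\le q\le L$, $b\in\Sc\cup\Crit$ and $z_q\ne b$. By Lemma \ref{typical}(1) and the absence of atoms, $\mu_z(U\setminus E_z)\to0$. Choose a smooth function $0\le\varphi_z\le1$, equal to $1$ on $E_z$, supported within distance $e^{-L^2}$ of $E_z$, and of $C^2$ norm $e^{O(L^2)}$.

Let $\tau_1$ be a smooth radial probability measure on $\{1\le|s|\le2\}$, and $\tau_r$ its dilation by $r$. For $i<n$ and $r\in\{\delta_z,\delta\}$, consider on $\Gamma$ the function $s=y_i-z$, of degree $O(D)$, and the measure
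$$m^r_{z,i}=D^{-1}\varphi_z\,s^*\tau_r.$$
The corresponding slice of $\hat T$ is $\varphi_z\int\mu_{z+s}\,d\tau_r(s)$. By \eqref{E1} and the H\"older continuity of $\gamma$,
\begin{equation}\label{mass}
(1-\eps/5)\hh(z)-o(1)\le\|m^r_{z,i}\|\le\hh(z)+o(1).
\end{equation}

Let $A_q$ and $B_q$ be the derivatives of $f_t^q(z(t)+s)$ with respect to $s$ and $t$. Call $(t,s)$ {\em regular} if $t\in\mathrm{supp}\,\varphi_z$, $\delta_z\le|s|\le2\delta$, and $\|B_q\|\ge d^{q/5}$ for $L\le q\le p$. Apply Lemma \ref{typical}(2) and \eqref{E1} with test forms of norm $e^{O(p)}$. They show that the non-regular points have $m^r_{z,i}$-mass $O(e^{-cL})$.

At a regular point $\|A_L\|=|s|^{e_z-1}e^{O(L^2)}$, by the definition of $E_z$, and $\|B_L\|=e^{O(L)}$. Moreover $A_{q+1}=f'A_q$ and $B_{q+1}=f'B_q+O(1)$. So $A_q/B_q$ is multiplied by $1+O(d^{-q/5})$ at each step $L\le q<p$. Since $dy_{i+p}=A_p\,ds+B_p\,dt$ on $\Gamma$, we get
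\begin{equation}\label{slope}
|dt+\kappa\,ds|\le2d^{-p/5}\|dy_{i+p}\|,\qquad|\kappa|=|s|^{e_z-1}e^{O(L^2)},
\end{equation}
with $\kappa=A_p/B_p$. The same holds within distance $3\rho$ of a regular point, because the $\|B_q\|$ are $e^{O(p)}$-Lipschitz.

For $l\le n+p$ we have $\int_\Gamma\|dy_l\|^2=O(D)$. By Markov's inequality and \eqref{slope}, outside a set of $m^r_{z,i}$-mass $O(e^{-cL})$,
\begin{equation}\label{slope2}
\|dy_l\|\le e^L|ds|/r\quad(l\le n+p),\qquad|dt/ds|=r^{e_z-1}e^{O(L^2)}.
\end{equation}

\medskip\noindent{\em Step 3. Two iterates are rarely near $\Sc$ at the same point.}
We show that, for $i\le j<n$ and $(z',j)\ne(z,i)$,
\begin{equation}\label{overlap}
m^{\delta_z}_{z,i}\{|y_j-z'|\le2\delta\}=O(e^{-cL}).
\end{equation}
If $j-i\le L$, this mass is zero by the definition of $E_z$. If $L<j-i\le L^8$, apply Lemma \ref{typical}(1) and \eqref{E1} with a test form of norm $e^{O(L^8)}$.

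Suppose $j-i>L^8$. Let $H$ be the set of points $(t,z(t)+s)$ with $(t,s)$ regular and $|s|\le2\delta_z$. Write $H^r$ for its $r$-neighbourhood and $H_t$ for its fibres. By \eqref{slope2}, the mass in \eqref{overlap} is at most
$$O(e^{-cL})+e^{O(L^2)}\delta_z^{-2e_z}\int\nu_{ij,t}\big(H_t\times\{|x-z'(t)|\le2\delta\}\big)|dt|^2.$$
Cover $H_t$ by $O(\rho^{-2})$ discs of radius $\rho$ centred on it, whose doubles have bounded overlap. By \eqref{E2} and then \eqref{E1}, the last integral is at most
$$Cn\delta^\alpha\int\mu_t(H^{2\rho}_t)|dt|^2+e^{-cL^7}\le\frac{Cn\delta^\alpha}D\int_{\{(t,y_i)\in H^{3\rho}\}}|dt|^2+2e^{-cL^7}.$$
By \eqref{slope}, the integral on the right is at most $De^{O(L^2)}\delta_z^{2e_z}$. Since $\delta^\alpha=e^{-\alpha L^3}$, this proves \eqref{overlap}.

\medskip\noindent{\em Step 4. Length and area.}
Write $\langle u,u'\rangle=\frac1D\int_\Gamma du\wedge d^cu'$. Put
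$$\phi=\max\Big(0,\ \max_{l<n}\big(\log\|dy_l/dt\|-2\gamma(t,y_l)\big)\Big),\qquad\psi=\min(\phi,T)/T.$$
Over $\B\setminus\Sigma$ we have $dd^c\phi\ge-[R]-2\sum_{l<n}(t,y_l)^*\hat T$, where $R$ is the ramification divisor of $\Gamma\to\B$. The last sum has mass $O(D)$. Near a point of $\Sigma$ with local parameter $\varpi$, we have $\phi\le C\log(1/|\varpi|)$ up to a bounded function, with $C$ independent of $Y$. So these points add at most $O(D)$ to the negative part of $dd^c\phi$. By \eqref{energy} and Proposition \ref{upper},
\begin{equation}\label{psi}
\langle\psi,\psi\rangle\le\frac{\deg R/D+O(1)}T\le\big(1-\eps/2+o(1)\big)\frac{n\chi}T.
\end{equation}

Let $\lambda_z$ be the radial function on $\C$ that vanishes for $|s|\ge2\delta$ and satisfies $dd^c\lambda_z=\frac{e_z-1}T(\tau_\delta-\tau_{\delta_z})$. It takes values in $[0,1]$. Define
$$\beta_{z,i}=\varphi_z\cdot\lambda_z(y_i-z),\qquad\beta=\sum_{z\in\Sc}\sum_{i<n}\beta_{z,i}.$$
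By \eqref{E1}, $\frac1D\int_{\{|y_i-z|\le2\delta\}}|d\varphi_z|^2\le e^{O(L^2)}\delta^\alpha$. Terms containing $d\varphi_z$ are therefore negligible in an integration by parts. If $u$ is $\psi$ or one of the $\beta_{z',j}$, we get
$$\langle u,\beta_{z,i}\rangle=\frac{e_z-1}T\int u\,d\big(m^{\delta_z}_{z,i}-m^\delta_{z,i}\big)+O(e^{-L}).$$
Together with \eqref{chi}, \eqref{mass} and \eqref{overlap}, this gives $\langle\beta,\beta\rangle\le(1+o(1))n\chi/T$.

Where \eqref{slope2} holds with $r=\delta_z$, we have $|ds/dt|\ge e^{T+L^3-O(L^2)}$, so $\psi=1$. Where it holds with $r=\delta$, we have $\phi=O(L^3)$, so $\psi=O(1/L)$. Hence $\langle\psi,\beta\rangle\ge(1-\eps/5-o(1))n\chi/T$. By the Cauchy--Schwarz inequality,
$$\langle\psi,\psi\rangle\ge\big(1-2\eps/5-o(1)\big)\frac{n\chi}T.$$
As $\chi>0$, this contradicts \eqref{psi}.
\end{proof}

\section{Proof of Theorem \ref{theorem} and Corollary \ref{corollary}}\label{s:proof}
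Let $Z\subset(\P^1)^2$ be an irreducible curve over $\overline K$ dominating both factors. We call $Z$ {\em $m$-small} if it contains at least $d^m$ points whose two coordinates have canonical height at most $d^{-m}$. We call it {\em balanced} if there is $\lambda>0$ with $\hh(v)=\lambda\hh(u)$ for all $(u,v)\in Z$. Points of large height show that $\lambda$ is then the ratio of the degrees of the two projections, so $\lambda\le\size Z$.

The following statement is a quantitative relative of the geometric Bogomolov theorem of N.~M.~Mavraki and H.~Schmidt \cite{MS}. We deduce it from Proposition \ref{relation}.

\begin{prop}\label{balanced}
There is $C_0$ such that, for $N\ge2$, every $m$-small curve $Z$ with $\size Z\le N$ and $m\ge C_0\log N$ is balanced.
\end{prop}
\begin{proof}
Let $k=\lceil C_1\log N\rceil$, where $C_1$ is so large that every quantity $N^{O(1)}$ below is at most $d^{k/2}$. Put $p=20k$ and assume $m\ge5k$. We first show:
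\begin{equation}\label{many}
\text{at least $d^{19k}$ points $u$ satisfy $(u,u_p)\in Z$ and $\hh(u)\le d^{-22k}$.}
\end{equation}

Choose $M=d^{k'}$ with $4Nd^{3k}\le M<4Nd^{3k+1}$. Consider bihomogeneous forms $P$ of bidegree $(M-1,4N)$, written in the basis $\ev_{k'}$ in the first variable. If $P(u,v_{3k})$ vanishes at $2MN+1$ points of $Z$, it vanishes on $Z$ by B\'ezout's theorem. Impose this at small points. We get $2MN+1$ linear conditions, each of height $O(k+N)$ by \eqref{evheight}, on $M(4N+1)$ unknowns. The absolute Siegel lemma \cite{RT} says that a subspace $W$ over $\overline K$ contains a nonzero vector of height at most $h(W)/\dim W+1$. So there is a solution $P\ne0$ of height $O(k+N)$.

For all but $M$ values of $u$, the form $P(u,\cdot)$ is nonzero, and $v_{3k}$ is one of its roots when $(u,v)\in Z$. Hence
$$d^{3k}\hh(v)\le M\hh(u)+O(k+N).$$
If moreover $v=u_p$, this gives $\hh(u)\le d^{-22k}$.

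It remains to count the solutions of $(u,u_p)\in Z$. There is a cover of the $u$-line carrying three distinct functions $w,w',w''$, each satisfying $(u,f^2(\cdot))\in Z$. Its degree, its genus and the degrees of these functions are $N^{O(1)}$. The cross-ratio of $u_{p-2},w,w',w''$ has degree at least $d^{p-2}-N^{O(1)}$. By the Riemann--Hurwitz formula it takes the values $0,1,\infty$ at no fewer than $d^{p-2}-N^{O(1)}$ points. All but $N^{O(1)}$ of them give solutions. This proves \eqref{many}.

Let $Y$ be the set of Galois conjugates of the points in \eqref{many}. They have degree at most $2Nd^p$. So Proposition \ref{relation} applies with $n=21k$ and $\eps=1/50$, as soon as $N\ge N_0$. We take $N_0\geq4$ so large that also $e^{n^{2/3}}\le\sqrt N$ for $N\geq N_0$.

\medskip\noindent{\em The case $N\le N_0$.} Run the construction with $N_0$ in place of $N$. By the last assertion of Proposition \ref{relation}, all the sets $Y$ lie in one finite set. Since $Z$ is determined by the points in \eqref{many}, only finitely many curves of size at most $N_0$ are $5k$-small. If $C_0$ is large enough, our curve $Z$ is therefore $m$-small for every $m$.

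Let $\overline L_1,\overline L_2$ be the pull-backs of the canonically metrized $\mathcal O(1)$ to the normalization of $Z$, and let $a_1,a_2$ be their degrees. They are nef, and $\overline L_1+\overline L_2$ has essential minimum zero. By the inequality of successive minima its self-intersection is zero, so $\overline L_1^2=\overline L_1\overline L_2=\overline L_2^2=0$. Thus $a_2\overline L_1-a_1\overline L_2$ has degree zero and self-intersection zero. By the Hodge index theorem over function fields, its height function is constant (see \cite{Carney} for both results). The small points show that the constant is zero. So $Z$ is balanced.

\medskip\noindent{\em The case $N>N_0$.} Proposition \ref{relation} gives $i<j\le21k$ and a curve $Z'$ with $\size Z'\le\sqrt N$. After replacing $Z'$ by a conjugate, at least $d^{18k}$ points $y$ satisfy both $(y,y_p)\in Z$ and $(y_i,y_j)\in Z'$. Given $y_i$, there are at most $d^k$ choices for $y_p$, and then at most $N$ for $y$. So $y_i$ takes at least $d^{16k}$ values. Intersecting $Z'$ with the graph of $f^{j-i}$ gives $j-i\ge15k$. Hence $i\le6k$ and $j\ge15k$. The irreducible curves
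$$(f^i,f^{\max(j-p,0)})(Z)\qquad\text{and}\qquad(\mathrm{id},f^{\max(p-j,0)})(Z')$$
have degrees at most $Nd^{6k}$ and $Nd^{5k}$. They share at least $d^{16k}$ points $(y_i,y_{\max(j,p)})$, so they are equal.

It follows that $Z'$ dominates both factors and is $(m-7k)$-small, and that $Z$ is balanced if $Z'$ is. For $C_0\ge28C_1$ we have $m-7k\ge C_0\log\sqrt N$. We have thus passed from $N$ to $\sqrt N$, and finitely many such steps lead to the first case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem}]
For (2), fix a small $\eps'>0$ and let $n=\lceil\log_dD/(1-\eps')\rceil$. For large $D$, Proposition \ref{relation} bounds every finite Galois-stable set of preperiodic points of degree at most $D$ by $2e^{2n^{2/3}}d^n=O(D^{1+\eps})$.

For (1) we may assume $\eps\le1$. Let $D_0$ be large. By Lemma \ref{place} we can choose $0<c\le1$ smaller than every positive height of a point of degree at most $D_0$. Suppose that $0<\hh(x)\le cD^{-1-\eps}$ with $D=\deg x$, and take such an $x$ with $D$ minimal. Then $D>D_0$.

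Put $n=\lfloor(1+\eps/3)\log_dD\rfloor$. For $j\le n$ we have $\hh(x_j)\le cD^{-\eps/2}$, so minimality gives $\deg x_j\ge D^{\eps/4}$. Apply Proposition \ref{relation}, with $\eps/5$ in place of $\eps$, to the Galois orbit of $x$. We obtain $i<j\le n$ and a curve $Z$ of size at most $N=e^{n^{2/3}}$. It contains at least $D^{\eps/4}/N\ge D^{\eps/5}$ conjugates of $(x_i,x_j)$ with distinct second coordinates, hence with distinct first coordinates. So $Z$ dominates both factors and is $m$-small with $m=\frac\eps5\log_dD$. By Proposition \ref{balanced} it is balanced.

Therefore $d^{j-i}=\hh(x_j)/\hh(x_i)\le N$. The curve $Z$ then meets the graph of $f^{j-i}$ in at most $2N^2$ points. This is less than $D^{\eps/5}$ when $D_0$ is large, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary}]
By Theorem \ref{theorem}(2), the preperiodic points of degree between $D/2$ and $D$ form $O(D^\eps)$ Galois orbits. Summing over the powers of two up to $2(d^n+1)$ gives the first assertion. The second follows from Theorem \ref{theorem}(1), since the points of $f^{-n}(a)$ have height $d^{-n}\hh(a)>0$.
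\end{proof}

\end{document}
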